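\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[margin=28mm]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dd}{\mathrm d}
\allowdisplaybreaks[2]
\title[The sharp range of Obata rigidity]
{The sharp range of Obata rigidity for $\sigma_k$-curvature on Einstein manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
Obata's theorem was recently extended by W.~Wu to the curvatures $\sigma_2$ and $\sigma_2/\sigma_1$ on all closed positive Einstein manifolds. We show that it extends no further.
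\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item In every sufficiently large dimension $n$, there is a closed positive Einstein manifold whose conformal class contains a non-Einstein admissible metric of constant $\sigma_k$-curvature for each $3\le k\le n$. The same holds for each quotient $\sigma_k/\sigma_l$ with $k\ge3$ and $l<k$.
\item In these dimensions, Obata rigidity for $\sigma_k/\sigma_l$, $0\le l<k\le n$, therefore holds on all closed positive Einstein manifolds if and only if $k\le2$.
\end{enumerate}
\end{abstract}
\maketitle

\section{Introduction}

By a theorem of Obata~\cite{Obata71}, a metric of constant scalar curvature in the conformal class of a closed Einstein manifold is again Einstein. Nothing is assumed about the Weyl tensor. On positive Einstein backgrounds, the same conclusion holds for the fourth-order $Q$-curvature, by V\'etois~\cite{Vetois}, and for the sixth-order $Q$-curvature, by D.~Lin and W.~Wu~\cite{LinWu}.

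For the fully nonlinear $\sigma_k$-curvatures, rigidity on the round sphere is due to Viaclovsky~\cite{V00}. The theorem of A.~Li and Y.~Y.~Li~\cite{LiLi03} includes the quotients $\sigma_k/\sigma_l$. On general positive Einstein manifolds, W.~Wu~\cite{Wu26} recently settled the case $k=2$. We treat all $k\ge3$, in all large dimensions.

\paragraph{\textbf{Curvature notation.}}
The Schouten tensor of an $n$-dimensional metric $g$ is
\[
 A_g\coloneqq\frac1{n-2}\Bigl(\Ric_g-\frac{R_g}{2(n-1)}g\Bigr).
\]
We write $\sigma_j$ for the $j$th elementary symmetric function, with $\sigma_0=1$, and $\sigma_j(A_g)$ for its value on the eigenvalues of $g^{-1}A_g$. The metric is \emph{$k$-admissible} if these eigenvalues lie in $\Gamma_k^+\coloneqq\{\sigma_1,\dots,\sigma_k>0\}$. For $0\le l<k\le n$, set
\[
 p_j\coloneqq\sigma_j\Big/\binom nj,\qquad f\coloneqq(p_k/p_l)^{1/(k-l)}.
\]

\paragraph{\textbf{Conformal metrics.}}
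Backgrounds are closed, connected, and normalized by $\Ric_{g_0}=(n-1)g_0$. We write $g=v^{-2}g_0$ and denote by $\mu$ the eigenvalue vector of $2g^{-1}A_g$. After scaling, an admissible metric with constant $\sigma_k/\sigma_l$ solves
\begin{equation}\label{eq:main}
 f(\mu)=1,\qquad \mu\in\Gamma_k^+.
\end{equation}
The function $v\equiv1$ is always a solution.

\subsection{Constant curvature metrics that are not Einstein}

\paragraph{\textbf{The problem of Chang, Gursky, and Yang.}}
Chang, Gursky, and Yang~\cite{CGY03} raised the possibility of carrying their Obata argument for $\sigma_2$ from the sphere to arbitrary Einstein manifolds. The question makes sense for every $k$: must each solution of \eqref{eq:main} be Einstein? The answer is negative for every $k\ge3$.

\begin{maintheorem}[Failure of rigidity for $k\ge3$]\label{main:counter}
There is an integer $n_0$ with the following property. For every $n\ge n_0$, there is a smooth, closed, simply connected manifold $(M^n,g_0)$ with $\Ric_{g_0}=(n-1)g_0$ such that, for all $3\le k\le n$ and $0\le l<k$, the class $[g_0]$ contains a smooth $k$-admissible metric $g$ which is not Einstein and satisfies
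\[
 \frac{\sigma_k(A_g)}{\sigma_l(A_g)}=\frac{\sigma_k(A_{g_0})}{\sigma_l(A_{g_0})}.
\]
For even $n$, $M$ is an $\mathbb S^2$-bundle over a complex projective space. For odd $n$, it is diffeomorphic to the product of such a bundle with $\mathbb S^3$.
\end{maintheorem}

\paragraph{\textbf{Comparison with earlier work.}}
C.~Chen, Gao, and W.~Wu~\cite{CGW1,CGW2} determined the dimensions in which the solution set of the $\sigma_k$-Yamabe problem can be noncompact in a nonround conformal class. In that problem the background need not be Einstein. Here it is Einstein, and a single background serves for all $k$ and $l$.

Our even-dimensional backgrounds belong to the family of B\'erard-Bergery~\cite{BB82} and Page and Pope~\cite{PP87}. L\"u, Page, and Pope~\cite{LPP04} found Einstein warped products of these bundles with spheres. In odd dimensions we need a warped product with prescribed asymptotics, and we construct it directly.

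\subsection{The range of rigidity}

\begin{maintheorem}[The sharp range]\label{main:range}
Let $n\ge n_0$ and $0\le l<k\le n$. The following are equivalent.
\begin{enumerate}[label=\textup{(\roman*)}]
\item On every closed positive Einstein $n$-manifold, each smooth $k$-admissible conformal metric with constant $\sigma_k/\sigma_l$ is Einstein.
\item $k\le2$.
\end{enumerate}
\end{maintheorem}

\paragraph{\textbf{Comparison with earlier work.}}
The implication from (ii) to (i) combines the theorems of Obata, of A.~Li and Y.~Y.~Li, and of W.~Wu~\cite[Theorems B and C]{Wu26}. See Gursky and Streets~\cite{GS18} for $\sigma_2$ in dimension four. Our contribution is the converse.

Some lower bound on $n$ is necessary, since three-dimensional Einstein manifolds are space forms. Our constant $n_0$ comes from a limiting argument and is not computed. The cases $k\ge3$ with $4\le n<n_0$ are not decided here.

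\subsection{Method of proof}

The background resembles a spherical suspension whose two vertices have been replaced by small caps (Section~\ref{sec:background}). We solve \eqref{eq:main} as an ordinary differential equation in the distance $t$ from the center of one cap, with $v(0)<1$. If $\dot v$ returns to zero before the center of the other cap for one initial value, then a larger initial value gives a global solution (Section~\ref{sec:shooting}).

To find such an initial value, we let $n\to\infty$. In the normal directions, a rescaled cap converges to the two-dimensional cigar, a limit familiar from gravity in large dimensions~\cite{EGT13}. There the equation becomes a scalar equation of first order. For $k\ge3$, it has a solution along which the mean of the tangential eigenvalues rises above $1$ (Section~\ref{sec:cap}). An almost conserved quantity carries this excess across the manifold and forces $\dot v$ to vanish (Section~\ref{sec:turn}).

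\section{Curvature identities}\label{sec:identities}

\paragraph{\textbf{Symmetric functions.}}
We use the following standard facts~\cite{HS99,Tr95}. On the convex cone $\Gamma_k^+$, the function $f$ is concave and homogeneous of degree one, and
\[
 \partial_if>0,\qquad \sum_i\partial_if\ge1,\qquad f\le p_k^{1/k}\le p_1.
\]
Deleting an entry of a vector in $\Gamma_k^+$ gives a vector in $\Gamma_{k-1}^+$. Since $p_k=0$ on $\partial\Gamma_k^+$, a bounded set of solutions of \eqref{eq:main} has compact closure in $\Gamma_k^+$. For the same reason, a path with $p_k=p_l$ which starts in $\Gamma_k^+$ stays there.

Put $\alpha=1/k$, $\theta=l/k$, and
\begin{equation}\label{id:H}
 H(m)\coloneqq\frac{e^m-e^{\theta m}}{1-\theta}
 =m\int_0^1e^{(\theta+(1-\theta)u)m}\,\dd u .
\end{equation}
The integral also defines $H$ for $\theta=1$. We have $H'=H+e^{\theta m}$. On $m\ge0$, the function $H$ is convex and
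\begin{equation}\label{id:H-bounds}
 me^{\theta m}\le H\le me^m,\qquad H'\le1+2H,\qquad 1-e^{-\alpha m}\le H/H'\le1.
\end{equation}
The last lower bound follows from $e^{-\theta m}H\ge e^{\alpha m}-1$.

\begin{lemma}[A normalized form of the equation]\label{id:expansion}
If $\mu_i=e^{\alpha m}(1+n\alpha z_i)$ for $1\le i\le n$, then $p_k(\mu)=p_l(\mu)$ is equivalent to
\begin{equation}\label{id:poly}
 \sum_{i=0}^nH_i(m)\sigma_i(z)=0,\qquad
 H_i\coloneqq\Bigl(\prod_{j=0}^{i-1}\frac{\partial_m-j\alpha}{1-j/n}\Bigr)H .
\end{equation}
Here $H_0=H$ and $H_1=H'$. If $m\ge0$ and $i\ge1$, then $0\le H_i\le iH'$.
\end{lemma}
\begin{proof}
We have $p_j(\mu)=e^{j\alpha m}\sum_ic_{j,i}\sigma_i(z)$ with $c_{j,i}=(n\alpha)^i\binom ji/\binom ni$, and $(1-\theta)H_i=c_{k,i}e^m-c_{l,i}e^{\theta m}$. This gives \eqref{id:poly}, and $H_i=0$ for $i>k$. For $i\le k$, we have $c_{k,i}\le1$, and the ratio $c_{l,i}/c_{k,i}=\binom li/\binom ki$ lies in $[1-i(1-\theta),1]$. Thus $0\le H_i\le H+ie^{\theta m}\le iH'$.
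\end{proof}

\paragraph{\textbf{The reference identity.}}
For completeness, we recall the argument for $k\le2$.

\begin{proposition}[W.~Wu]\label{id:Wu}
If $p_1(\mu)\ge1$ and $p_2(\mu)\le p_1(\mu)$ on $M$, then $g$ is Einstein. This applies to every solution of \eqref{eq:main} with $k\le2$.
\end{proposition}
\begin{proof}
Put $u=1/v$. With reference scalar curvature $n(n-1)$, the identity \cite[(2.11)]{Wu26} integrates to
\[
 \int_M\Bigl[(p_1-1)u^{-1}\bigl(|\nabla_gu|_g^2+1\bigr)+u(p_1-p_2)\Bigr]\dd v_g=0 .
\]
Hence $p_1=p_2=1$, and all $\mu_i$ equal $1$. For $k\le2$, the hypotheses follow from $p_2\le p_1^2$.
\end{proof}

\paragraph{\textbf{Radial formulas.}}
Let $t$ be a distance function of $g_0$ whose level sets have constant principal curvatures $\kappa_2(t),\dots,\kappa_n(t)$, with mean $h$. A dot denotes $\dd/\dd t$. For $v=v(t)$, the conformal transformation law gives
\begin{equation}\label{id:radial}
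 \mu_1=v^2-\dot v^2+2v\ddot v,\qquad \mu_i=v^2-\dot v^2+2v\dot v\kappa_i\quad(i\ge2).
\end{equation}
The mean of $\mu_2,\dots,\mu_n$ is $\bar\mu\coloneqq v^2-\dot v^2+2v\dot vh$. The traced Riccati equation reads $\dot h+h^2+1=-\frac1{n-1}\sum_i(\kappa_i-h)^2$. Thus $h$ is decreasing, and differentiation gives
\begin{align}
 \dot{\bar\mu}&=\Bigl(h-\frac{\dot v}v\Bigr)(\mu_1-\bar\mu)-\frac{2v\dot v}{n-1}\sum_i(\kappa_i-h)^2,\label{id:mubar}\\
 \dot P&=\frac{\dot v(\mu_1-1)}{2v^2},\qquad P\coloneqq\frac{v^2+\dot v^2+1}{2v}.\label{id:P}
\end{align}
Here $P$ is the usual auxiliary function of Obata's argument. Finally, choose $\rho>0$ with $\dot\rho=h\rho$, and measure the failure of umbilicity by
\[
 \chi\coloneqq\frac1{n(1+|h|)}\sum_i|\kappa_i-h|.
\]

\section{Einstein manifolds with two small caps}\label{sec:background}

Write $n=2N+2+d$ with $d\in\{0,3\}$, and put $\gamma=(n-2)/(2N)$ and $K_B=n-2+2\gamma$. Let $g_B$ be the Fubini--Study metric on $B=\mathbb{CP}^N$ with Einstein constant $K_B$ and K\"ahler form $\omega_B$. If $d=3$, let $g_F$ be the round metric on $F=\mathbb S^3$ with Einstein constant $n-2$. If $d=0$, everything that refers to $F$ or to the function $\psi$ below is omitted.

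On the circle bundle of degree $q$ over $B$, take a connection form $\eta$, scaled so that $\dd\eta=2\sqrt\gamma\,\omega_B$. Its integral over a fiber is $4\pi\sqrt\gamma(N+1)/(qK_B)$. We consider
\begin{equation}\label{bg:metric}
 g_0=y^{-2}\Bigl(\frac{\dd s^2}V+V\eta^2+g_B+e^{2\psi}g_F\Bigr),\qquad V=1-U,\qquad |s|<L,
\end{equation}
where $y>0$, $U$, and $\psi$ are smooth even functions on $[-L,L]$, with $U<1$ in the interior and $U(L)=1$. The circles collapse at $s=\pm L$ with cone angle $2\pi$ exactly when
\begin{equation}\label{bg:quant}
 U'(L)=\frac{qK_B}{\sqrt\gamma(N+1)}.
\end{equation}
In that case $g_0$ is smooth on a closed simply connected manifold $M$ of the type stated in Theorem~\ref{main:counter}.

Let $t\in[0,D]$ be the distance from $\{s=-L\}$. The reflection $t\mapsto D-t$ is an isometry. With $T=y'/y$, the principal curvatures are
\begin{equation}\label{bg:kappa}
 \kappa_B=-y\sqrt V\,T,\qquad \kappa_\eta=\kappa_B+\frac{yV'}{2\sqrt V},\qquad \kappa_F=\kappa_B+y\sqrt V\,\psi',
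\end{equation}
with multiplicities $2N$, $1$, and $d$.

\begin{proposition}[The backgrounds]\label{bg:main}
For all large $n$, there are smooth metrics \eqref{bg:metric} on $M$ with $\Ric_{g_0}=(n-1)g_0$, and numbers $\varepsilon=\varepsilon_n\to0$, with the following properties. Put $t_r=\varepsilon r/n$.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item At $t=t_r$, uniformly for bounded $r$ as $n\to\infty$,
\[
 \varepsilon\kappa_B\to\tanh\frac r2,\qquad \frac{\varepsilon r}n(\kappa_\eta-\kappa_B)\to\frac r{\sinh r},\qquad \frac\varepsilon n(\kappa_F-\kappa_B)\to0 .
\]
\item There are absolute constants $C,r_0$ such that, for each fixed $r\ge r_0$ and all large $n$,
\begin{equation}\label{bg:middle}
 \sup_{[t_r,D-t_r]}\chi\le Ce^{-r},\qquad
 \int_{t_r}^{D-t_r}\Bigl(\frac{\rho}{\rho(t_r)}\Bigr)^nn(1+|h|)\chi^2\,\dd t\le Ce^{-2r}.
\end{equation}
\end{enumerate}
\end{proposition}

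\paragraph{\textbf{The Einstein equations.}}
For $\hat g=y^2g_0$, the submersion formulas~\cite[Chapter 9]{Besse} show that $\Ric_{\hat g}$ and $y^{-1}\nabla^2_{\hat g}y$ are diagonal, with these eigenvalues:
\[
\begin{array}{c|c|c}
 &\Ric_{\hat g}&y^{-1}\nabla_{\hat g}^2y\\ \hline
 \partial_s&-\frac12V''-d(V\psi''+\frac12V'\psi'+V\psi'^2)&V(T'+T^2)+\frac12V'T\\[2pt]
 \text{circle}&-\frac12V''-\frac d2V'\psi'+(n-2)V&\frac12V'T\\[2pt]
 B&K_B-2\gamma V&0\\[2pt]
 F&(n-2)e^{-2\psi}-(V\psi')'-dV\psi'^2&VT\psi'
\end{array}
\]
The metric $g_0$ is Einstein if and only if $\Ric_{\hat g}+(n-2)y^{-1}\nabla_{\hat g}^2y$ is pointwise a multiple of $\hat g$. With $\Theta\coloneqq(n-2)T-d\psi'$, this means
\begin{equation}\label{bg:system}
\begin{aligned}
 \Theta'&=(n-2)(1-T^2)+d\psi'^2,\\
 U''&=\Theta U'+2K_BU,\\
 V\psi''&=(\Theta V+U')\psi'+E,\qquad E\coloneqq(n-2)(e^{-2\psi}-1)-2\gamma U .
\end{aligned}
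\end{equation}

\begin{lemma}\label{bg:ode}
There is an absolute constant $s_0\ge1$ with the following property. Fix a sufficiently large $L_*$. For all large $n$, the system \eqref{bg:system} has a solution as in \eqref{bg:metric} and \eqref{bg:quant}, with $|L-L_*|<2$ and $U>0$. Uniformly in $s$ as $n\to\infty$, it satisfies
\begin{equation}\label{bg:asymp}
 T=\tanh s+o(1),\qquad \frac{U'}{nU}=\tanh s+o(1),
\end{equation}
as well as $T'(0)\to1$ and $|\psi'|\le C(L_*)\widetilde U$, where $\widetilde U(s)\coloneqq U(\max\{|s|,s_0\})$.
\end{lemma}
\begin{proof}
We solve \eqref{bg:system} for $s\ge0$ with
\[
 \Theta(0)=U'(0)=\psi'(0)=0,\qquad U(0)=u_0\coloneqq(\cosh\xi)^{-n},\qquad \psi(0)=j,
\]
where $|\xi-L_*|\le1$, and extend by reflection.

\paragraph{\textbf{Step 1. Asymptotics.}}
Consider an interval starting at $0$ on which $s\le L_*+2$, $U<1$, and $|\psi'|\le n^{1/4}$. The function $\vartheta=\Theta/(n-2)$ satisfies $\vartheta'=1-(\vartheta+o(1))^2+o(1)$. Hence $\vartheta$ and $T$ equal $\tanh s+o(1)$. The function $Q=U'/(nU)$ is nonnegative and satisfies
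\[
 Q'=nQ(\Theta/n-Q)+2K_B/n,\qquad Q(0)=0,\qquad 2\le2K_B/n\le3 .
\]
For fixed $\beta>0$ and large $n$, the functions $\tanh s\pm\beta$ are barriers. This proves \eqref{bg:asymp} on the interval. If the bound on $\psi'$ persists, then $U$ reaches $1$ at a point $L$ with
\begin{equation}\label{bg:end}
 L=\xi+o(1),\qquad U'(L)=n(\tanh\xi+o(1)).
\end{equation}
The values permitted by \eqref{bg:quant} have spacing $2+o(1)$. If $d=0$, the intermediate value theorem in $\xi$ therefore completes the proof. From now on $d=3$.

\paragraph{\textbf{Step 2. The interval $[0,1]$.}}
Let $\varphi$ solve the linearized equation
\[
 \varphi''=(n-2)(\varphi'\tanh s-2\varphi),\qquad\varphi(0)=1,\quad\varphi'(0)=0.
\]
We claim that, for large $n$,
\begin{equation}\label{bg:linear}
 \varphi(1)\ge1,\qquad\varphi'(1)\ge n\varphi(1)/10 .
\end{equation}
In the variable $z=\sinh s$, the equation is $(1+z^2)\varphi_{zz}-(n-3)z\varphi_z+2(n-2)\varphi=0$. Differentiation gives $\partial_z^3\varphi(0)=0$, $\partial_z^4\varphi(0)=8(n-2)$, and
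\[
 (1+z^2)\partial_z^5\varphi=(n-9)z\,\partial_z^4\varphi+(n-11)\partial_z^3\varphi .
\]
Thus $\partial_z^4\varphi$ is increasing and is at least $(1+z^2)^{(n-9)/2}$. By Taylor's formula, $\varphi=1-(n-2)z^2+z^4\mathcal R(z)$, where $\mathcal R$ is increasing and is exponentially large in $n$ for $s\ge1/2$. On $1/2\le s\le1$, it follows that $\varphi\ge1$ and $\varphi'\tanh s=z\varphi_z\ge4\varphi$. Hence $\varphi(1)\ge2\varphi(1/2)$, and $\varphi''\ge n\varphi'/5$ on this interval. Integration proves \eqref{bg:linear}.

Near the solution $(\tanh s,0,0,0,0)$, \eqref{bg:system} is a regular first-order system for $(\vartheta,U,U',\psi,\psi')$. Its right-hand side has first and second derivatives of size $O(n)$. By Gronwall's inequality, there is an absolute $C_1\ge1$ such that $u_0,|j|\le e^{-C_1n}$ implies, on $[0,1]$,
\[
 |\varphi|+|\varphi'|+U'/u_0\le e^{C_1n},\qquad |\psi-j\varphi|+|\psi'-j\varphi'|\le e^{C_1n}(u_0+j^2).
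\]
Put $s_0=1+16C_1$. Take $L_*>s_0+2$ so large that $u_0\le e^{-13C_1n}$, and restrict $j$ to $|j|\le j_0\coloneqq e^{2C_1n}u_0$. The last error is then $o(j_0)$.

\paragraph{\textbf{Step 3. A barrier for $\psi'$.}}
For $1\le s\le L_*+2$, let $W=W_1+W_2$, where
\[
 W_1=\tfrac12j_0\varphi'(1)e^{n(s-1)/2},\qquad W_2=e^{200(L_*+2-s)}U'/n .
\]
Follow the solution while $U<1$ and $|\psi'|\le W$. As long as Step 1 applies, we have
\[
 \Theta\ge3n/4,\qquad U'\ge3nU/4,\qquad 2K_BU/U'\le3 .
\]
Consequently $W_2\le C(L_*)U$, $W_1(s_0)\le1$, and $W_1\le U$ for $s\ge s_0$. So $W\le C(L_*)$, and Step 1 continues to apply.

We also have $W'\ge nW/2$ and $U\le2W$. By \eqref{bg:linear}, $n|\psi(1)|\le40W(1)$. Hence $n|\psi|\le42W$ and $|E|\le132W$. At a point where $\pm\psi'=W$, the system and $U+V=1$ give
\begin{align*}
 V(\pm\psi'-W)'&=\bigl(V(\Theta-\tfrac n2)+U'\bigr)W_1+\bigl(V(200-2K_BU/U')+U'\bigr)W_2\pm E\\
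 &\ge197W-132W>0 .
\end{align*}
Thus every contact with the barrier is a transversal exit.

\paragraph{\textbf{Step 4. Choice of the parameters.}}
We apply Wa\.zewski's method~\cite{Waz47} on the rectangle of parameters $(\xi,j/j_0)$. Let $\mathcal O_\pm$ be the set of parameters for which there is a first $s\ge1$ with $|\psi'|\ge W$ and $U<1$, and $\pm\psi'>0$ there. These sets are disjoint, and they are open by Step 3. Since $W_2(1)=o(j_0)$, Step 2 shows that $\mathcal O_\pm$ contains the side $j=\pm j_0$. The complement of their union is compact and separates these two sides. It therefore contains a connected set $Z$ which meets both sides $\xi=L_*\pm1$.

For parameters in $Z$, the solution reaches $U=1$ with $|\psi'|\le W$ on $[1,L)$, and \eqref{bg:end} holds. For fixed $n$, $U''$ is bounded uniformly on $Z$, so $U'(L)$ is continuous on $Z$. Hence \eqref{bg:quant} holds at some point of $Z$, for some integer $q$. Since $U(s_0)\ge e^{12C_1n}u_0$, Steps 2 and 3 give $|\psi'|\le C(L_*)\widetilde U$. Also $\psi''(0)\to0$, so $T'(0)\to1$.

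Finally, $V\psi'\to0$ as $s\to L$, so
\[
 \psi'(s)=-\frac1{V(s)}\int_s^LE(\tilde s)\exp\Bigl(-\int_s^{\tilde s}\Theta\Bigr)\dd\tilde s .
\]
As $V$ has a simple zero at $L$, $\psi'$ is continuous up to $L$. If $\psi'\in C^i$, then $\Theta,E\in C^{i+1}$ and $U\in C^{i+3}$, and the formula gives $\psi'\in C^{i+1}$. Thus the solution is smooth up to $L$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{bg:main}]
Evaluating the Ricci tensor along $B$ at $s=0$ gives the Einstein constant $y^2(n-2+2\gamma U+VT')=y(0)^2(n-1+o(1))$. Choose $y(0)$ so that it equals $n-1$. Now let $L_*\to\infty$ with $n$, so slowly that \eqref{bg:asymp} remains valid and
\[
 y=(1+o(1))\cosh s,\qquad|\psi'|\le o(n)\widetilde U
\]
uniformly. Put $\varepsilon=1/y(L)$.

For bounded $r$, we have $s+L=O(1/n)$, $\varepsilon y\to1$, and $T\to-1$. Moreover,
\[
 \frac{\dd\sqrt V}{\dd r}=\frac{\varepsilon yV'}{2n}=(1+o(1))\frac{1-V}2 .
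\]
Thus $\sqrt V=(1+o(1))\tanh(r/2)$, and \eqref{bg:kappa} proves (i).

On $[t_r,D-t_r]$ we have $\widetilde U\le5e^{-r}$ and
\[
 \frac h{y\sqrt V}=\frac{\dd\log\rho}{\dd s}=-\tanh s+O(e^{-r})+o(1).
\]
If $r_0$ is large, $1+|h|$ is therefore comparable to $y$. Hence $\chi\le C\widetilde U$ and $(1+|h|)\,\dd t\le C\,\dd s$. The $s$-derivative of $\log(\rho^n\widetilde U^2)$ is at most $-n/2$ for $s\le-s_0$, and at most $2n$ on $[-s_0,0]$. By symmetry, the integral in \eqref{bg:middle} is at most
\[
 Ce^{-2r}\bigl(1+ns_0e^{2ns_0-n(L-s_0-1)/2}\bigr).
\]
Since $L\to\infty$, this proves (ii).
\end{proof}

\section{Reduction to a turning solution}\label{sec:shooting}

In this section, the background of Proposition~\ref{bg:main} and the integers $k\ge3$ and $l$ are fixed. Constants may depend on them, and differential operators refer to $g_0$.

\paragraph{\textbf{The initial value problem.}}
Consider a system
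\begin{equation}\label{sh:singular}
 \frac{\dd}{\dd t}(t\omega)=\Phi(t,\omega,w),\qquad\frac{\dd w}{\dd t}=\Psi(t,\omega,w),
\end{equation}
where $\Phi,\Psi$ and their derivatives in $(\omega,w)$ are continuous. Suppose that $\Phi=\omega_0$ and $\partial_\omega\Phi=-1$ at $(0,\omega_0,w_0)$. The equations
\[
 \omega(t)=t^{-2}\int_0^t\tilde t\,(\Phi+\omega)\,\dd\tilde t,\qquad w(t)=w_0+\int_0^t\Psi\,\dd\tilde t
\]
define a contraction on a short interval, in the norm $\|\omega\|_\infty+C\|w\|_\infty$ with $C$ large. Thus there is a unique continuous solution with initial value $(\omega_0,w_0)$, and it depends continuously on all these data.

Call $\delta\in(0,1]$ \emph{allowed} if $f(\lambda,\lambda,\delta^2,\dots,\delta^2)=1$ for some $\lambda\ge1$. By monotonicity, $\lambda$ is unique and continuous in $\delta$, and every number in $[\delta,1]$ is then allowed. Solving \eqref{eq:main} for $\ddot v$ gives a system \eqref{sh:singular} for $\omega=\dot v/t$ and $w=v$, with $w_0=\delta$ and $\omega_0=(\lambda-\delta^2)/(2\delta)$. The condition $\partial_\omega\Phi=-1$ follows from $t\kappa_\eta\to1$ and the symmetry of $f$. We obtain a maximal radial solution $v_\delta$ on a subinterval of $[0,D)$. It is $C^2$ across $\{t=0\}$, and hence smooth by elliptic regularity. It can be continued within $[0,D)$ as long as $\log v$, $\dot v$, and $\ddot v$ stay bounded.

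If $\delta<1$, then $\ddot v_\delta(0)>0$. We say that $v_\delta$ \emph{turns} if $\dot v_\delta$ has a zero in $(0,D)$, and we denote the first such zero by $t(\delta)$. At this point $\ddot v\le0$ and $\mu_i=v^2$ for $i\ge2$, so $v\ge1$. Equality would give $v\equiv1$ by uniqueness. Therefore
\begin{equation}\label{sh:transversal}
 v_\delta(t(\delta))>1,\qquad\ddot v_\delta(t(\delta))<0 .
\end{equation}

\begin{lemma}[A priori estimate]\label{sh:estimate}
Let $\delta_1$ be allowed. For all $\delta\in[\delta_1,1)$ such that $v_\delta$ turns, $\log v_\delta$ is uniformly bounded in $C^2(\{t\le t(\delta)\})$.
\end{lemma}
\begin{proof}
Since $k\ge3$, deleting $\mu_1$ and the circle eigenvalue leaves a vector with positive sum:
\[
 (n-2)(v^2-\dot v^2)+2v\dot v(2N\kappa_B+d\kappa_F)>0 .
\]
As $\kappa_B$ and $\kappa_F$ are bounded, $w=\log v$ is bounded in $C^1$.

For the second derivatives we follow S.~Chen~\cite{Chen05}. The equation is
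\[
 f(g_0^{-1}A_g)=\tfrac12e^{-2w},\qquad A_g=\nabla^2w+\dd w\otimes\dd w+\tfrac12(1-|\nabla w|^2)g_0 .
\]
Let $f^{ij}$ be the derivative of $f$ in its matrix argument, and let $\mathcal T=\sum_if^{ii}\ge1$. The function $Q=\Delta w+|\nabla w|^2$ is negative on the boundary, by \eqref{sh:transversal}. At an interior maximum of $Q$, we have $|\nabla\Delta w|\le C|\nabla^2w|$. Differentiate the equation once and twice, use concavity, and commute derivatives. At that point this gives
\begin{align*}
 f^{ij}(\Delta w)_{ij}&\ge-2f^{ij}w_{ia}w_{ja}+\mathcal T|\nabla^2w|^2-C\mathcal T(1+|\nabla^2w|),\\
 f^{ij}(|\nabla w|^2)_{ij}&\ge2f^{ij}w_{ia}w_{ja}-C\mathcal T(1+|\nabla^2w|).
\end{align*}
The sum of the left-hand sides is nonpositive, so $|\nabla^2w|\le C$ there. Thus $Q\le C$ everywhere. Since $|A_g|\le\tr A_g$ on $\Gamma_2^+$, the lemma follows.
\end{proof}

\begin{proposition}[From a turning solution to a global solution]\label{sh:global}
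If $v_{\delta_1}$ turns for some allowed $\delta_1<1$, then \eqref{eq:main} has a smooth non-Einstein solution on $M$.
\end{proposition}
\begin{proof}
Let $\mathcal U$ be the set of $\delta\in[\delta_1,1)$ for which $v_\delta$ turns, and let $\delta^*=\sup\mathcal U$. By \eqref{sh:transversal}, $\mathcal U$ is relatively open.

\paragraph{\textbf{Step 1. We have $\delta^*<1$.}}
Since $M$ is not a sphere, the Lichnerowicz--Obata theorem~\cite{Obata62} gives $\lambda_1(-\Delta)>n$. By odd reflection, the first Dirichlet eigenvalue of $\{t\le D/2\}$ also exceeds $n$. Adding a small constant to its eigenfunction gives $\phi>0$ with $(\Delta+n)\phi<0$ on this closed half.

As $\delta\to1$, we have $v_\delta\to1$ in $C^2$ on this half. Hence $1-v_\delta$ solves a linear elliptic equation $\mathcal L_\delta(1-v_\delta)=0$ whose coefficients converge uniformly to those of $\Delta+n$. For $\delta$ near $1$, we get $\mathcal L_\delta\phi<0$. If $1-v_\delta$ had a first zero $t'\le D/2$, then $(1-v_\delta)/\phi$ would have a positive interior maximum on $\{t\le t'\}$, which is impossible. So $v_\delta<1$ on $[0,D/2]$.

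Suppose that such a $v_\delta$ turns. Then $t(\delta)>D/2$ by \eqref{sh:transversal}, and $\bar\mu(D/2)<1$ because $h(D/2)=0$. The inequality $p_1\ge1$ reads $\mu_1-\bar\mu\ge n(1-\bar\mu)$. On $[D/2,t(\delta)]$ we have $h\le0\le\dot v$, so \eqref{id:mubar} gives $\dot{\bar\mu}\le0$ wherever $\bar\mu<1$. Hence $v^2=\bar\mu<1$ at $t(\delta)$, contrary to \eqref{sh:transversal}.

\paragraph{\textbf{Step 2. The limiting solution.}}
By Step 1 and openness, $\delta^*\notin\mathcal U$. Choose $\delta_j\in\mathcal U$ with $\delta_j\to\delta^*$ and $t(\delta_j)\to t^*$. Since $\ddot v_{\delta^*}(0)>0$, we have $t^*>0$. By continuous dependence, $v=v_{\delta^*}$ exists on $[0,t^*)$ and satisfies the bounds of Lemma~\ref{sh:estimate}. If $t^*<D$, then $v$ extends past $t^*$ with $\dot v(t^*)=0$, which is a contradiction. Thus $t^*=D$.

\paragraph{\textbf{Step 3. Regularity at $t=D$.}}
The function $\omega=\dot v/(t-D)$ is bounded, since $\dot v\kappa_\eta$ is bounded. As a function of $-\log(D-t)$, it approaches each of its upper and lower limits along a sequence on which its derivative $\omega-\ddot v$ tends to zero. Along either sequence, $\mu$ tends to a solution of \eqref{eq:main} of the form $(\lambda,\lambda,v(D)^2,\dots,v(D)^2)$. There is at most one such $\lambda$, so $\omega$ converges. By strict monotonicity of $f$, $\ddot v$ has the same limit. Thus $v\in C^2(M)$, and $v$ is smooth by elliptic regularity.

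At $t=0$, two eigenvalues are at least $1$ and the others equal $(\delta^*)^2<1$. So $g$ is not Einstein.
\end{proof}

\section{The limiting equation on a cap}\label{sec:cap}

Throughout this section, either $(\alpha,\theta)=(1/k,l/k)$ with integers $k\ge3$ and $0\le l<k$, or $\alpha=0$ and $\theta\in[0,1]$. These pairs form a compact set. With $H$ as in \eqref{id:H}, put
\[
 J\coloneqq H''-\alpha H'=(1-\alpha)H'+\theta e^{\theta m}.
\]
The function $e^{-\theta m}H'$ increases from $-\theta/(1-\theta)$ to $+\infty$. If $\theta>\alpha$, then $J$ has exactly one zero $-a_*<0$. It is simple, and $H'(-a_*)<0$. Otherwise $J>0$ everywhere, and we set $a_*=\infty$. For $m>-a_*$,
\begin{equation}\label{cap:signs}
 J>0,\qquad H'/J\text{ is nondecreasing and at most }3/2,\qquad H'^2-HJ>0 .
\end{equation}
The last inequality is clear for $m<0$. For $m\ge0$, it follows from $H'^2-HH''=e^{(1+\theta)m}$.

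Fix $0<a<a_*$ and put $\delta^2=e^{-\alpha a}$, $S=\tanh(r/2)$, and $\tau=2\log\cosh(r/2)$. For a function $\zeta(r)$, define
\begin{gather*}
 \nu=\delta^2+\alpha S\zeta,\qquad x=\frac{\zeta'}\nu,\qquad b=\frac\zeta{\nu\sinh r},\\
 m=\frac{\log\nu}\alpha,\qquad\bar m=m+\frac{\log(1+\alpha b)}\alpha .
\end{gather*}
For $\alpha=0$, the last two formulas mean $m=-a+S\zeta$ and $\bar m=m+b$. The \emph{cap equation} is
\begin{equation}\label{cap:eq}
 H(m)+H'(m)(x+b)+J(m)xb=0,
\end{equation}
or equivalently
\begin{equation}\label{cap:factor}
 \Bigl(x+\frac{H'}J\Bigr)\Bigl(b+\frac{H'}J\Bigr)=\frac{H'^2-HJ}{J^2}.
\end{equation}
We impose $\zeta(0)=0$ and take for $x(0)=b(0)$ the unique positive root of \eqref{cap:eq} at $m=-a$. Both factors in \eqref{cap:factor} are then positive. This is a problem of type \eqref{sh:singular} for $\omega=\zeta/r$. Since $S'=S/\sinh r$ and $\dd\tau=S\,\dd r$, the solution satisfies
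\begin{equation}\label{cap:m}
 \frac{\dd m}{\dd\tau}=x+b=\frac{Jb^2-H}{H'+Jb}.
\end{equation}

\begin{lemma}[Global behavior]\label{cap:global}
The solution exists for all $r>0$, with both factors in \eqref{cap:factor} positive. The function $\zeta$ is positive and bounded, $\bar m$ is bounded, and $\limsup_{r\to\infty}\bar m\le0$. If $m(r_1)>0$, then
\begin{equation}\label{cap:persist}
 H(\bar m(r))\ge H(m(r))\ge H(m(r_1))e^{-r}\qquad(r\ge r_1).
\end{equation}
\end{lemma}
\begin{proof}
At a first positive zero of $\zeta$ we would have $b=0$, $H'>0$, and $x=-H/H'>0$, which is impossible. If $m\ge0$, then $x<0$ by \eqref{cap:eq}. Hence $\zeta$ is bounded, and $m$ stays in a compact subset of $(-a_*,\infty)$.

The factor $b+H'/J$ is a smooth function of $(r,\zeta)$ with positive $\zeta$-derivative. When it is small, $\zeta'$ is large and positive by \eqref{cap:factor}, so the factor increases. It therefore stays away from zero on bounded intervals, and the solution is global.

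Since $b\to0$, \eqref{cap:m} gives $\limsup\bar m=\limsup m\le0$. For $m>0$ it also gives $\dd m/\dd\tau\ge-H/H'$, so $e^\tau H(m)$ is nondecreasing. As $1\le e^\tau\le e^r$, we obtain \eqref{cap:persist}.
\end{proof}

For $\theta=0$, equation \eqref{cap:factor} reads
\begin{equation}\label{cap:pure}
 \bigl(1+(1-\alpha)x\bigr)\bigl(1+(1-\alpha)b\bigr)=\alpha+(1-\alpha)e^{-m}.
\end{equation}
The arithmetic--geometric mean inequality and \eqref{cap:m} then give $\dd e^{m/2}/\dd\tau\ge1/4$ wherever $e^{m/2}\le1/2$. Thus, for every $a$,
\begin{equation}\label{cap:lower}
 e^{m/2}\ge\min\{1/2,\tau/4\}\qquad(\theta=0).
\end{equation}

\begin{lemma}[All equations except $\sigma_3$]\label{cap:large}
If $(\alpha,\theta)\ne(1/3,0)$, then the value $m(2)$ at $r=2$ tends to $+\infty$ as $a\uparrow a_*$. If $\alpha=\theta=0$, then $m(2)\ge ca-C$ with $c>0$.
\end{lemma}
\begin{proof}
Let $\alpha=\theta=0$. On $1\le r\le2$, \eqref{cap:lower} gives $m\ge-C$, so $\zeta\ge a-C$ and $b\ge ca-C$. Since $x>-1$, integrating \eqref{cap:m} proves the claim.

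In the other cases, $\alpha>0$ or $a_*<\infty$, so it suffices to prove $\zeta(2)\to\infty$. Suppose that $\zeta(2)$ is bounded along a sequence $a\uparrow a_*$. Since $x>-H'/J\ge-3/2$ and $\nu\le1+\zeta$, the function $(1+\zeta)e^{3r/2}$ is increasing. Hence $\zeta\le C$ on $[0,2]$. There are three cases.

If $\theta>\alpha$, then $m+a_*\le a_*-a+Cr$, and $\nu$ lies between positive constants. Thus
\[
 \zeta'>-\nu\frac{H'}J\ge\frac c{a_*-a+Cr}-C .
\]
If $\theta=\alpha>0$, then $\delta\to0$ and $\nu\le\delta^2+Cr$. Since $k\ge3$,
\[
 \zeta'>-\nu\frac{H'}J=\frac{\alpha\nu^{2-k}-\nu}{1-\alpha}\ge\frac c{\delta^2+Cr}-C .
\]
If $\theta=0$ and $\alpha=1/k$ with $k\ge4$, then again $\delta\to0$. Multiplying \eqref{cap:pure} by $\nu^2$ and using $\nu+\zeta/\sinh r\le C/r$ gives
\[
 \zeta'\ge cr\nu^{2-k}-C\ge\frac{cr}{(\delta^2+Cr)^2}-C .
\]
In each case $\int_0^2\zeta'\,\dd r\to\infty$, a contradiction.
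\end{proof}

\begin{lemma}[The $\sigma_3$ equation]\label{cap:three}
If $(\alpha,\theta)=(1/3,0)$, then $\liminf_{r\to\infty}e^r\bar m>0$ for some $a$.
\end{lemma}
\begin{proof}
By \eqref{cap:persist}, we may assume that $Y\coloneqq e^m=\nu^3\le1$ for all $a$ and $r$. With $u=e^{-\tau}=1-S^2$, we have
\begin{equation}\label{cap:Y}
 \frac{\dd Y}{\dd\tau}=\frac{1-Y+\frac23b^2Y}{1+\frac23b},\qquad b=\frac32\,\frac u{1-u}\Bigl(1-\frac{\delta^2}\nu\Bigr).
\end{equation}
For $\tau\ge1$, the function $Q=e^\tau(Y-1)$ therefore satisfies $|\dd Q/\dd\tau|\le Ce^{-\tau}(1+|Q|)$, with $C$ independent of $\delta$. Hence $Q=c_\delta+O(e^{-\tau})$ for a constant $c_\delta$, uniformly in $\delta$, and
\begin{equation}\label{cap:limit}
 \lim_{\tau\to\infty}e^\tau\bar m=c_\delta+\tfrac32(1-\delta^2).
\end{equation}

By \eqref{cap:lower} and \eqref{cap:Y}, along a sequence $\delta\to0$ the functions $Y$ converge locally uniformly on $\tau>0$. The limit $Y_0$ is positive and solves \eqref{cap:Y} with $\delta=0$. By the uniformity above, $c_\delta\to c_0\coloneqq\lim_{u\to0}(Y_0-1)/u$. The limiting equation is linear and can be written as
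\[
 -\frac{\dd}{\dd u}\,\frac{GY_0}{u(1-u)}=\frac G{u^2},\qquad G(u)\coloneqq\frac{e^{-u/2}}{\sqrt{1-u}}=\exp\sum_{j\ge2}\frac{u^j}{2j}.
\]
Since $Y_0>0$, integration over $(u,1)$ gives, as $u\to0$,
\[
 \frac{GY_0}{u(1-u)}\ge\frac1u-1+\mathcal I+o(1),\qquad\mathcal I\coloneqq\int_0^1\frac{G-1}{u^2}\,\dd u .
\]
As $G=1+O(u^2)$, we obtain $c_0\ge\mathcal I-2$. Finally,
\[
 \mathcal I>\int_0^1\frac{\log G}{u^2}\,\dd u=\sum_{j\ge2}\frac1{2j(j-1)}=\frac12 .
\]
Thus $c_0+3/2>0$, and \eqref{cap:limit} is positive for some small $\delta$.
\end{proof}

\begin{remark}[The threshold]
For $\sigma_2$, the corresponding equation with $\delta=0$ has the solution $Y_0=2(1-u)^2/(2-u)$, for which $e^\tau\bar m\to-1/2$. The sign thus changes between $k=2$ and $k=3$, in agreement with Proposition~\ref{id:Wu}.
\end{remark}

\begin{proposition}[Choice of the initial value]\label{cap:choice}
\leavevmode
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
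\item If $\alpha>0$, there is $a\in(0,a_*)$ with $\liminf_{r\to\infty}e^r\bar m(r)>0$.
\item If $\alpha=0$, then for every $\beta>0$ there are $a\in(0,a_*)$ and $r$ with $H(\bar m(r))=5(a+1)$ and $(a+1)^3e^{-2r}\le\beta$.
\end{enumerate}
\end{proposition}
\begin{proof}
Part (i) follows from Lemmas~\ref{cap:global}--\ref{cap:three}. In part (ii), Lemma~\ref{cap:large} gives $H(m(2))/(a+1)^3\to\infty$ as $a\uparrow a_*$. Since $\bar m\ge m$ and $\limsup\bar m\le0$, for $a$ near $a_*$ there is $r\ge2$ with $H(\bar m(r))=5(a+1)$. By \eqref{cap:persist},
\[
 (a+1)^3e^{-2r}\le25(a+1)^5H(m(2))^{-2}\longrightarrow0 .\qedhere
\]
\end{proof}

\section{Construction of a turning solution}\label{sec:turn}

We return to the backgrounds of Proposition~\ref{bg:main}. The first lemma follows the solution through the first cap. The second follows it between the caps.

\begin{lemma}[Convergence on the cap]\label{tu:cap}
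Consider a sequence of triples $(n,k,l)$ with $n\to\infty$, $3\le k\le n$, and $(1/k,l/k)\to(\alpha,\theta)$. Fix $a\in(0,a_*)$ and $r>0$, and put $\delta=e^{-a/(2k)}$. For large $n$, $\delta$ is allowed, and $v=v_\delta$ exists on $[0,t_r]$ with $\dot v>0$ on $(0,t_r]$. At $t_r$,
\[
 2k\log v\to-a,\qquad k\dot v\to0,\qquad k\log\bar\mu\to\bar m(r),
\]
where $\bar m$ belongs to the cap equation with parameters $\alpha,\theta,a$.
\end{lemma}
\begin{proof}
Use $r=nt/\varepsilon$ as the variable, and put $\zeta=2kv\dot v/\varepsilon$ and $w=2k\log v$. Denote the tangential eigenvalues by $\mu_\eta,\mu_B,\mu_F$. Put $m=k\log\mu_B$, and write
\[
 \mu_1=\mu_B(1+nx/k),\qquad\mu_\eta=\mu_B(1+nb/k),\qquad\mu_F=\mu_B(1+nz/k).
\]
By \eqref{id:radial},
\begin{gather*}
 \mu_B=v^2+\frac{\zeta\varepsilon\kappa_B}k-\frac{\varepsilon^2\zeta^2}{4k^2v^2},\qquad
 \mu_Bx=\zeta'-\frac1n\Bigl(\zeta\varepsilon\kappa_B+\frac{\varepsilon^2\zeta^2}{2kv^2}\Bigr),\\
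 \mu_Bb=\frac\zeta r\,\frac{\varepsilon r}n(\kappa_\eta-\kappa_B),\qquad
 \mu_Bz=\zeta\,\frac\varepsilon n(\kappa_F-\kappa_B),\qquad w'=\frac{\varepsilon^2\zeta}{nv^2}.
\end{gather*}
Apply Lemma~\ref{id:expansion} to the vector whose nonzero entries are $x$, $b$, and $d$ copies of $z$. Only the terms with $i\le5$ occur. Their coefficients converge smoothly on bounded sets, and the first three tend to the functions $H,H',J$ of Section~\ref{sec:cap}.

At $r=0$ the equation is $H_0+2H_1b+H_2b^2=0$ with $m=-a$. For large $n$ we have $H_0<0<H_2$, so there is a positive root, and $\delta$ is allowed. The coefficient of $x$ is positive near the solution of the cap equation, by Lemma~\ref{cap:global}. We thus obtain systems \eqref{sh:singular} for $(\zeta/r,w)$. By Proposition~\ref{bg:main}(i), they converge, with their derivatives in the unknowns, to the cap equation coupled with $w'=0$. Continuous dependence gives uniform convergence of $\zeta/r$ and $w$ on bounded intervals. The limits now follow from
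\[
 k\dot v=\frac{\varepsilon\zeta}{2v},\qquad\bar\mu=\mu_B\Bigl(1+\frac{n(b+dz)}{(n-1)k}\Bigr).\qedhere
\]
\end{proof}

In the next lemma, $H$ has the parameter $\theta=l/k$. Put $\bar m=k\log\bar\mu$, and define $\tilde a\ge0$ and $I$ by
\[
 \cosh\frac{\tilde a}{2k}=P,\qquad I=\Bigl(\frac\rho v\Bigr)^nH(\bar m).
\]
On the round sphere, $I$ is a first integral of the radial equation; for $l=0$ see~\cite{V00,CHY05}.

\begin{lemma}[Passage between the caps]\label{tu:middle}
For each $\Lambda\ge1$ there is $c_\Lambda>0$, independent of $n,k,l,r$, with the following property. Suppose that \eqref{bg:middle} holds at $r$, and that $v=v_\delta$ has $\dot v>0$ on $(0,t_r]$. Assume that $a_0\coloneqq-2k\log v(t_r)$ and $m_0\coloneqq\bar m(t_r)$ are positive, and put $K=1+a_0+m_0$. If
\begin{gather}
 \tilde a(t_r)\le a_0+\tfrac12,\qquad K\le\Lambda k,\qquad K^3e^{-2r}(1+m_0^{-1})\le c_\Lambda,\label{tu:small}\\
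 H(m_0)\,e^{(n/k-1)a_0/2}>4(a_0+1),\label{tu:large}
\end{gather}
then $v$ turns.
\end{lemma}
\begin{proof}
Suppose that $v$ does not turn, so that $\dot v>0$ on its interval of existence. Consider the maximal subinterval of $[t_r,D-t_r]$ starting at $t_r$ on which $v$ exists and
\begin{equation}\label{tu:boot}
 \tilde a\le a_0+1,\qquad\tfrac12\le I/I(t_r)\le2 .
\end{equation}
On this interval $\bar\mu>1$. Constants below depend only on $\Lambda$.

\paragraph{\textbf{Step 1. A gradient bound.}}
Since $P=\cosh(\log v)+\dot v^2/(2v)$, we have
\begin{equation}\label{tu:v}
 2k|\log v|\le a_0+1,\qquad\dot v\le CK/k,\qquad\dot v/v\le C_2 .
\end{equation}
We claim that
\begin{equation}\label{tu:grad}
 k\dot v(1+|h|)\le CK .
\end{equation}
If $0\le h\le C_2$, this follows from \eqref{tu:v}. If $h<0$, then $\bar\mu>1$ gives $2v\dot v|h|\le v^2-1\le CK/k$. If $h(t)>C_2$, then $\rho/v$ increases on $[t_r,t]$, because $h$ is decreasing. Hence $H(\bar m)\le2H(m_0)$, and $\bar m\le2m_0$ by convexity. Thus $2v\dot vh=\bar\mu-v^2+\dot v^2\le CK/k$.

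\paragraph{\textbf{Step 2. Quadratic errors.}}
Write $\mu_i=\bar\mu(1+nz_i/k)$. Then $\sum_{i\ge2}z_i=0$, and \eqref{tu:grad} gives $\sum_{i\ge2}|z_i|\le CK\chi$. This bound is small if $c_\Lambda$ is small. Since $|\sigma_i(z_2,\dots,z_n)|\le(CK\chi)^i/i!$, Lemma~\ref{id:expansion} yields
\begin{equation}\label{tu:z}
 z_1=-\frac{H(\bar m)}{H'(\bar m)}+O(K^2\chi^2).
\end{equation}
Put $\mathcal E=n(1+|h|)\chi^2$. By \eqref{id:mubar} and \eqref{tu:grad}, $\dot{\bar m}=n(h-\dot v/v)z_1+O(K\mathcal E)$. The leading terms of $\dot I$ cancel, and \eqref{id:H-bounds} gives
\[
 |\dot I|\le CK^2(\rho/v)^nH'(\bar m)\,\mathcal E\le CK^2\bigl(I+(\rho/v)^n\bigr)\mathcal E .
\]
Likewise, \eqref{tu:z} and \eqref{id:H-bounds} give $\mu_1\le1+C\bar\mu(n/k)K^2\chi^2$. Here $\bar\mu\le C$ by \eqref{tu:v} and \eqref{tu:grad}. Thus \eqref{id:P} gives $\dot P\le CK^3k^{-2}\mathcal E$.

Now $v\ge v(t_r)$, and $\rho\ge\rho(t_r)$ because $\log\rho$ is concave and symmetric. Integrating, and using \eqref{bg:middle} and $H(m_0)\ge m_0$, we obtain
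\[
 \Bigl|\frac I{I(t_r)}-1\Bigr|\le CK^2e^{-2r}(1+m_0^{-1}),\qquad
 \tilde a^2-\tilde a(t_r)^2\le8k^2\bigl(P-P(t_r)\bigr)_+\le CK^3e^{-2r}.
\]
For small $c_\Lambda$, these estimates strictly improve \eqref{tu:boot}. Since $\mu$ also stays bounded, the solution exists and satisfies \eqref{tu:boot} on all of $[t_r,D-t_r]$.

\paragraph{\textbf{Step 3. The contradiction.}}
At $t=D-t_r$, put $w=2k\log v$. There $h<0$, so $1<\bar\mu\le v^2$ and $0<\bar m\le w\le a_0+1$. Since $\rho(D-t_r)=\rho(t_r)$, \eqref{tu:boot} gives
\[
 (a_0+1)e^w\ge H(\bar m)\ge\tfrac12H(m_0)\exp\Bigl(\frac n{2k}(w+a_0)\Bigr).
\]
As $n\ge k$, the exponent is at least $w-\frac12+(n/k-1)a_0/2$. This contradicts \eqref{tu:large}, because $2\sqrt e<4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:counter}]
Take the backgrounds of Proposition~\ref{bg:main}. By Proposition~\ref{sh:global}, it suffices to find a turning solution for every $(k,l)$ when $n$ is large. Suppose that this fails along a sequence of triples with $n\to\infty$. Pass to a subsequence with $(1/k,l/k)\to(\alpha,\theta)$.

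For fixed $a$ and $r\ge r_0$, Lemma~\ref{tu:cap} provides solutions with $a_0\to a$, $\tilde a(t_r)\to a$, and $m_0\to\bar m(r)$, where $\bar m$ belongs to the cap equation. In particular, the first condition in \eqref{tu:small} holds for large $n$.

If $\alpha>0$, choose $a$ by Proposition~\ref{cap:choice}(i), and put $\Lambda=2+a+\sup|\bar m|$. Since $\bar m(r)\ge ce^{-r}$ for large $r$, we can fix $r$ so that \eqref{tu:small} holds for large $n$. Condition \eqref{tu:large} holds for large $n$ because $n/k\to\infty$.

If $\alpha=0$, put $\Lambda=1$, and choose $a$ and $r$ by Proposition~\ref{cap:choice}(ii). By \eqref{id:H-bounds}, $1\le\bar m(r)\le5(a+1)$. If $\beta$ is small, then $r\ge r_0$, and \eqref{tu:small} holds for large $n$ because $k\to\infty$. Condition \eqref{tu:large} holds for large $n$ because $H(m_0)\to5(a+1)$.

In both cases Lemma~\ref{tu:middle} gives a turning solution, a contradiction.
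\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:range}]
Proposition~\ref{id:Wu} gives (i) for $k\le2$. Theorem~\ref{main:counter} shows that (i) fails for $k\ge3$.
\end{proof}

\end{document}
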